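\documentclass[10pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{sketch}{Sketch of main result}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\arccosh}{arccosh}

\title{The boundary of the trapped region of a spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

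\begin{document}

\begin{abstract}
The trapped region of a spacetime is the union of its closed trapped surfaces. The location of its boundary has been an open problem even for the Vaidya spacetime. We show that in every four-dimensional spacetime the region covered by immersed closed trapped surfaces is a future set, and that its boundary is a viscosity solution of $\lambda_1+\lambda_2=0$, where $\lambda_1\leq\lambda_2\leq\lambda_3$ are the principal curvatures. We then locate the boundary exactly in spherically symmetric collapse with inflowing mass, where immersed spheres and embedded surfaces give the same answer. In the Vaidya spacetime it is the solution of $\ed r/\ed v=1-2m(v)/r$ which tends to the final Schwarzschild radius. The proofs transfer the tension of a spacelike surface to many copies of trapped surfaces, through small pieces of minimal surfaces bent in the time direction.
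\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec 1}
\noindent
One of the simplest models for the formation of a black hole is the Vaidya spacetime \cite{V}, with the metric
\begin{align}\label{eqn vaidya}
g=-\Big(1-\frac{2m(v)}{r}\Big)\ed v^2+2\,\ed v\,\ed r+r^2\big(\ed\theta^2+\sin^2\theta\,\ed\phi^2\big).
\end{align}
We take the mass function $m$ smooth and non-decreasing, zero for $v\leq0$, positive for $v>0$, and with a finite limit $m_\infty$. Thus radiation falls into a flat region and leaves a Schwarzschild black hole behind. The round spheres with $r<2m$ are trapped in the sense of Penrose \cite{Pe}: both future null expansions are negative. There are many other trapped surfaces, which leads to the following notion, going back to Hayward \cite{Ha}.

\begin{definition}
The trapped region $\cT$ of a spacetime is the union of its closed trapped surfaces. The trapping boundary is $\cB=\partial\cT$.
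\end{definition}

Surfaces are allowed to be immersed unless we call them embedded. The proof of Penrose's incompleteness theorem applies to both kinds.

The trapping boundary does not depend on a slicing and makes no reference to null infinity. Tubes of marginally trapped surfaces, in contrast, are far from unique. Le \cite{Le} showed that in a perturbed Schwarzschild spacetime each nearly spherically symmetric incoming null hypersurface carries its own marginally trapped surface, and asked for the structure of the set of these surfaces because of its bearing on the various notions of horizon, the trapping boundary among them.

Inside one spacelike slice, the boundary of the region enclosed by outer trapped surfaces satisfies an elliptic equation: it is marginally outer trapped \cite{AM}, \cite{Ei}. Much less has been known about $\cB$. Under additional assumptions, \cite{Ha} found it to be foliated by marginal surfaces. Eardley \cite{Ea} conjectured that outer trapped surfaces extend up to the event horizon. Ben-Dov \cite{BD} proved this for Vaidya spacetimes, and showed that trapped surfaces do not extend so far. Bengtsson and Senovilla \cite{BS1} constructed trapped surfaces entering the flat region of \eqref{eqn vaidya}. In \cite{BS2} they showed that $\cB$ is not a marginally trapped tube in general, and found a spacelike barrier which no closed trapped surface can cross. The known examples stay well short of this barrier \cite{ABS}, and the location of $\cB$ was left as an open problem, see also the survey \cite{Se}. Further obstructions to trapped surfaces are given in \cite{MS}, \cite{Do}.

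In this paper, we find the equation satisfied by the trapping boundary, and we locate it in spherical collapse.

\begin{sketch}
In any four-dimensional spacetime, every point in the chronological future of a closed trapped surface lies on a closed trapped surface. The trapping boundary is an achronal Lipschitz hypersurface, and the sum of its two smallest principal curvatures vanishes in the viscosity sense.

In a spherically symmetric collapse with inflowing mass, a point lies outside the trapped region if and only if the gradient line of the area radius through it reaches, at least in the limit, the final radius of the black hole. This remains true if only immersed spheres, or only embedded surfaces, are admitted.
\end{sketch}

The precise statements are theorems \ref{thm structure} and \ref{thm location}. The first needs no symmetry, field equation or energy condition. By the second, the spherical marginally trapped tube, the trapping boundary and the event horizon of \eqref{eqn vaidya} are given respectively by
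\begin{align*}
0=1-\frac{2m}{r},\qquad \frac{\ed r}{\ed v}=1-\frac{2m}{r},\qquad 2\,\frac{\ed r}{\ed v}=1-\frac{2m}{r},
\end{align*}
each with $r\to2m_\infty$ as $v\to\infty$. The middle hypersurface is the barrier of \cite{BS2}, which is therefore sharp. It is argued in \cite{BS2} that $\cB$ stays away from this barrier. For the classes of surfaces considered here, each single trapped surface does so, but their union does not.

The idea of the proof is that trappedness is an open condition. A closed trapped surface can absorb a small force in any normal direction, so many copies of it can absorb a large one. The proof has four parts.
\begin{enumerate}[label=\roman*.]
\item \emph{Trapped necks in section \ref{sec 3}.} A small catenoid becomes trapped when it is bent slightly in time. The timelike mean curvature gained in this way dominates the gluing errors, so no linearised operator has to be inverted.
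\item \emph{Construction of trapped surfaces in section \ref{sec 4}.} A spacelike sphere which is trapped outside $\cT$ is made trapped everywhere by joining it to many trapped surfaces.
\item \emph{The equation of the trapping boundary in section \ref{sec 5}.} We apply ii. to small discs.
\item \emph{Spherical collapse in sections \ref{sec 6}--\ref{sec 8}.} To obtain embedded surfaces, we replace the catenoids by Karcher's saddle towers \cite{Kr}.
\end{enumerate}

Joining surfaces by catenoids and resolving intersections by Scherk towers are techniques from the theory of minimal and constant mean curvature surfaces, see Kapouleas \cite{K1}, \cite{K2}. The condition $\lambda_1+\lambda_2\geq0$ appears as an obstruction to trapped surfaces in the work of Dotti \cite{Do}. Its Euclidean counterpart is studied in \cite{HL}, and is related to hulls by minimal discs in \cite{DF}.

The surfaces we construct have no bound on their area or curvature, and the embedded ones have no bound on their genus. We do not determine the region covered by surfaces which are both embedded and spheres. Without symmetry, our results concern immersed surfaces only.

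\section{Mean curvature vector and trapped region}\label{sec 2}
In this section, we fix the conventions and collect the formulae used later.

\subsection{Formulae of the mean curvature vector}
Let $(M,g)$ be a smooth time-oriented Lorentzian manifold of signature $(-,+,+,+)$. A surface is a smooth spacelike immersion $X:\Sigma\to M$ of a two-dimensional manifold, with induced metric $\gamma$. Its second fundamental form $\II$ is the normal part of the covariant derivative, and $H=\tr_\gamma\II$. The expansion along a future null normal $L$ is $-g(H,L)$. Hence the surface is \emph{trapped} at a point exactly when $H$ is past timelike there. We often use that the past timelike vectors form an open convex cone.

In coordinates with Christoffel symbols $\Gamma$, we have
\begin{align}\label{eqn H}
H=\Big(\gamma^{ij}\big[\nabla^2_{ij}X+\Gamma(\partial_iX,\partial_jX)\big]\Big)^{\perp}.
\end{align}
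Here $\nabla^2$ acts on the components of $X$. It may be the Hessian of any auxiliary metric on $\Sigma$, since a change of connection only adds tangential terms. For a function $u$ on $M$ and a tangent plane $P$ of the surface,
\begin{align}\label{eqn hess}
\Hess_\gamma(u\circ X)=\Hess u|_P+\ed u(\II),\qquad \Delta_\gamma(u\circ X)=\tr_P\Hess u+\ed u(H).
\end{align}

Let $N$ be a spacelike hypersurface with future unit normal $n$. Put $k(U,V)=g(D_Un,V)$, where $D$ is the connection of $g$, and let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the eigenvalues of $k$. Then $\lambda_1+\lambda_2$ is the minimum of $\tr_Pk$ over the planes $P$ tangent to $N$. If $N$ is a regular level set of a function $u$ increasing to the future, then $\Hess u|_{TN}$ is a negative multiple of $k$. A surface in $N$, with mean curvature vector $H_N$ in $N$, satisfies
\begin{align}\label{eqn slice}
H=H_N+(\tr_Pk)\,n.
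\end{align}

Near a point of a surface we use \emph{Fermi coordinates} $(y,z)\in\R^2\times\R^{1,1}$, defined by the normal exponential map. Here $y$ are normal coordinates on the surface, and $z$ are the components of a normal vector in a radially parallel orthonormal frame. At the origin, $g$ equals the Minkowski metric $\eta$. Let $H_0$ be the mean curvature vector of $\{z=0\}$ at the origin, and $\Delta$ the flat Laplacian in $y$. By \eqref{eqn H}, a graph $z=h(y)$ has
\begin{align}\label{eqn graph}
H=H_0+\Delta h+O(R)\qquad\text{where}\quad |y|+|h|+|\partial h|=O(R),\quad|\partial^2h|=O(1).
\end{align}
Norms of coordinate expressions are always Euclidean.

\subsection{Admissible surfaces}
Until the end of section \ref{sec 5}, we fix one of two classes of closed immersed surfaces, either all of them or only the spheres, and call its members \emph{admissible}. Both classes contain the spheres and are closed under connected sums. We write $\cT$ for the union of the admissible trapped surfaces, and $\cG$ for the set of pairs $(p,P)$ where $P$ is a tangent plane at $p$ of such a surface.

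\begin{lemma}\label{lem open}
$\cG$ is open in the bundle of spacelike planes, and $\cT$ is open in $M$. For $(p,P)$ in a compact subset of $\cG$, the corresponding trapped surfaces can be chosen from finitely many $C^\infty$-compact families of trapped surfaces.
\end{lemma}
\begin{proof}
The pairs near $(p,P)$ are its images under a smooth finite-dimensional family of diffeomorphisms near the identity. Such diffeomorphisms keep a given closed trapped surface trapped. The last statement follows by taking a finite cover.
\end{proof}

\section{Trapped catenoidal necks}\label{sec 3}
In this section, we construct a trapped neck between two nearly tangent sheets.

\subsection{The model neck}
Let $R\to0$ be a small parameter. We work in a fixed Fermi coordinate neighbourhood, with a metric $g_R$ such that
\begin{align}\label{eqn gR}
g_R\to g\ \text{ smoothly},\qquad g_R(0)=\eta+O(R).
\end{align}
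Except in lemma \ref{lem planes}, we shall have $g_R=g$. Fix positive constants $c,C$ and an orthonormal basis $e_0,e$ of $\R^{1,1}$ with $e_0$ future timelike. Let
\begin{align*}
\epsilon=R^{1/2},\qquad C^{-1}R^2\leq a\leq CR^2.
\end{align*}
On the cylinder with coordinates $(s,\alpha)$, define
\begin{align}\label{eqn zeta}
\rho=a\cosh s,\qquad y=\rho\,(\cos\alpha,\sin\alpha),\qquad \zeta(s)=as\,e-\tfrac12\epsilon as^2e_0.
\end{align}
The map $(y,as\,e)$ is a catenoid in the Euclidean space $\R^2\oplus\R e$, with metric $\gamma_c=\rho^2(\ed s^2+\ed\alpha^2)$. Its components are harmonic, so
\begin{align}\label{eqn gain}
\Delta_{\gamma_c}(y,\zeta)=-\frac{\epsilon a}{\rho^2}\,e_0.
\end{align}
The two halves of the neck are the graphs of $\zeta(\pm\sigma(|y|))$, where $\sigma(\rho)=\arccosh(\rho/a)$. For $\rho\geq cR$,
\begin{align}\label{eqn sigma}
\sigma(\rho)=\log(2\rho/a)+O(a^2/\rho^2),
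\end{align}
and the error keeps this bound under repeated application of $\rho\partial_\rho$. All estimates in this section are uniform when the fixed data range over compact families.

\subsection{Estimate of the mean curvature vector of the neck}
Let $\xi(s)$ be a smooth function equal to $0$ for $s\leq-1$ and to $1$ for $s\geq1$.

\begin{lemma}\label{lem neck}
Let $h_\pm:\{|y|\leq cR\}\to\R^{1,1}$ be smooth, with
\begin{align*}
h_+(0)=h_-(0),\qquad |h_\pm|+|\partial h_\pm|\leq CR,\qquad|\partial^2h_\pm|\leq C.
\end{align*}
Suppose that $H_0+\Delta h_\pm$ take values in a fixed compact set of past timelike vectors. Then for small $R$, the surface
\begin{align*}
X(s,\alpha)=\big(y,\ \zeta(s)+b\big),\qquad b=(1-\xi(s))h_-(y)+\xi(s)h_+(y),\qquad\rho\leq cR,
\end{align*}
is spacelike and trapped.
\end{lemma}
\begin{proof}
We take derivatives and their norms with respect to $\gamma_c$. Note that $|s|=O(|\log R|)$ and $|X|=O(R)$. Where $\xi$ is not constant, $\rho$ is comparable to $a$ and $h_+-h_-=O(Ra)$. Therefore
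\begin{align*}
|\nabla b|=O(R),\qquad|\nabla^2b|=O(1+Ra/\rho^2).
\end{align*}
The function $\frac12\epsilon as^2$ has gradient of norm $\epsilon|s|/\cosh s\leq\epsilon$, and Hessian $O(\epsilon a(1+|s|)/\rho^2)$. Since $e_0$ is $\eta$-orthogonal to the catenoid and $\epsilon^2=R$, we obtain
\begin{align*}
|\gamma-\gamma_c|=O(R),\qquad e_0^\perp=e_0+O(\epsilon),\qquad|\nabla^2X|=O(1+a/\rho^2).
\end{align*}
In particular $X$ is spacelike and the normal projections are uniformly bounded. Substituting these estimates and \eqref{eqn gain} into \eqref{eqn H} gives
\begin{align}\label{eqn neck}
H=-\frac{\epsilon a}{\rho^2}\big(e_0+O(\epsilon)\big)+Z,\qquad Z=O(1).
\end{align}
All errors of size $Ra/\rho^2$ have been put in the first term, which is past timelike.

For $\pm s\geq1$ we can identify $Z$. Since $y$ is harmonic on the catenoid, $\Delta_{\gamma_c}b=\Delta h_\pm+O(a^2/\rho^2)$. The tangent plane is within $O(a/\rho+\epsilon)$ of the $y$-plane. Hence
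\begin{align*}
Z=H_0+\Delta h_\pm+O(a/\rho)+o(1).
\end{align*}
So there is $\ell\geq\cosh1$, independent of $R$, such that $Z$ is past timelike for $\rho\geq\ell a$ and small $R$. There $H$ is a sum of two past timelike vectors. For $\rho\leq\ell a$, we have $\epsilon a/\rho^2\geq\epsilon/(\ell^2a)\to\infty$, and the first term of \eqref{eqn neck} dominates $Z$.
\end{proof}

\subsection{Closing an end of the neck by a trapped surface}

\begin{lemma}\label{lem cap}
Suppose that the graph of $h$ over $\{|y|\leq\rho_0\}$ is trapped for $g$, with $h(0)=0$ and $\partial h(0)=0$. Let $\chi(y)$ be a cut-off function supported in $\{|y|<\rho_0\}$ and equal to $1$ near $0$, and let $z_0=O(R^2|\log R|)$ be a constant vector. Then for small $R$ and either sign, the graph of
\begin{align*}
h+q,\qquad q=\chi\cdot\big(\zeta(\pm\sigma(|y|))+z_0\big),
\end{align*}
over $\{cR\leq|y|\leq\rho_0\}$ is trapped for $g_R$.
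\end{lemma}
\begin{proof}
Write $\rho=|y|$. By \eqref{eqn zeta}, \eqref{eqn sigma} and the harmonicity of $\log\rho$,
\begin{align*}
|q|+|\partial q|=O(R),\qquad|\partial^2q|=O(a/\rho^2)+o(1),\qquad\Delta q=o(1).
\end{align*}
In particular $\partial^2q$ is bounded. Moreover $\gamma^{ij}=\delta^{ij}+O(\rho)$. By \eqref{eqn H}, the mean curvature vectors of the two graphs differ by
\begin{align*}
(\gamma^{ij}\partial^2_{ij}q)^\perp+o(1)=O\big(|\Delta q|+\rho|\partial^2q|\big)+o(1)=o(1),
\end{align*}
which proves the lemma.
\end{proof}

If $h_+=h+z_0$ in lemma \ref{lem neck}, then the graph with the plus sign continues the end $s>0$ of the neck smoothly, and it agrees with the graph of $h$ near $|y|=\rho_0$. The same holds for the other end.

\section{Construction of immersed trapped surfaces}\label{sec 4}
In this section, we show that inside $\cT$ the trapping condition can be disregarded.

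\subsection{Trapped surfaces with a prescribed tangent plane}

\begin{lemma}\label{lem planes}
If $p\in\cT$, then $(p,P')\in\cG$ for every spacelike plane $P'\subset T_pM$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be an admissible trapped surface with tangent plane $P$ at $p$. Any two spacelike hyperplanes of $T_pM$ share a plane. Applying the argument twice, we may therefore assume that $P'\neq P$ lies in $P\oplus\R e$, where $e$ is a unit spacelike normal of $P$.

Use the Fermi coordinates of $\Sigma$ at $p$. Take two copies of $\Sigma$ and join them by a neck, using lemma \ref{lem neck} with $a=R^2$, $h_\pm=0$, and lemma \ref{lem cap} with $h=0$, $z_0=0$ at both ends. This gives an admissible surface $\Sigma_R$, which for small $R$ is trapped for any family of metrics satisfying \eqref{eqn gR}.

Every plane in $P\oplus\R e$ other than $P$ is parallel to a tangent plane of the catenoid, at a value of $(s,\alpha)$ independent of $R$. Hence $\Sigma_R$ has a point within $O(R^2)$ of the origin where its tangent plane is within $O(\epsilon)$ of $P'$. Choose an isometry $\Psi_R$ of $\eta$, tending to the identity, which takes this point to the origin and this plane to $P'$. Cut it off at a fixed distance to obtain diffeomorphisms of $M$ converging smoothly to the identity. Since $\Psi_R(0)=O(R^2)$, the metrics $g_R=\Psi_R^*g$ satisfy \eqref{eqn gR}. Thus $\Psi_R(\Sigma_R)$ is trapped for $g$, and it is tangent to $P'$ at $p$.
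\end{proof}

\subsection{Correction of the mean curvature vector by many necks}

\begin{proposition}\label{pro pin}
Let $X:\Sigma\to M$ be a spacelike immersed sphere which is trapped at every point outside $X^{-1}(\cT)$. Then $X(\Sigma)\subset\cT$.
\end{proposition}
\begin{proof}
It is sufficient to turn $X$ into an admissible trapped surface by a modification inside $X^{-1}(\cT)$.

Let $\nu_0,\nu_1$ be an orthonormal normal frame with $\nu_0$ future timelike. The points where $X$ is not trapped form a compact subset of the open set $X^{-1}(\cT)$. Hence there is a smooth $\mu\geq0$, compactly supported in $X^{-1}(\cT)$, such that $H-\mu\nu_0$ is past timelike on all of $\Sigma$. The normals $e_\pm=-\nu_0\pm\sqrt2\,\nu_1$ are unit spacelike, and $e_++e_-=-2\nu_0$.

\emph{Step i. Positions and sizes of the necks.} Let $J$ be a large integer, to be fixed before $R\to0$. Choose a maximal $R/J$-separated set $\{p_i\}$ in $(\Sigma,\gamma)$. The Voronoi cell of $p_i$ has diameter at most $2R/J$, and area $A_i$ comparable to $(R/J)^2$. Keep only the indices with $\mu(p_i)\geq1/J$. For these put
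\begin{align*}
a_i=\frac{\mu(p_i)A_i}{4\pi},
\end{align*}
which is comparable to $R^2$ for fixed $J$. Let $p_i^+=p_i$, and let $p_i^-$ be a point at distance $R/(4J)$ from $p_i$. We call the points $p_i^\pm$ the poles. With $c=1/(20J)$, any two poles are at least $5cR$ apart.

\emph{Step ii. The surface away from the poles.} Take a smooth radial function $\varphi$, compactly supported in the open unit disc of $\R^2$, with integral $1$. Let $W$ be the radial solution of
\begin{align*}
\Delta W=2\pi(\varphi-\delta_0)
\end{align*}
which vanishes outside the unit disc. Then $W+\log|y|$ is smooth. Let $y_i^\pm$ be normal coordinates centred at $p_i^\pm$, and $e_i^\pm$ the radially parallel extension of $e_\pm(p_i^\pm)$. Define the normal field
\begin{align*}
w=\sum_{i,\pm}a_i\,W(y_i^\pm/R)\,e_i^\pm.
\end{align*}
For small $R$ it is supported in $X^{-1}(\cT)$. At each point, only $O(J^2)$ terms are non-zero. At distance at least $cR$ from all poles, the derivatives of $w$ of order $j\leq2$ are $O(R^{2-j})$. By \eqref{eqn graph}, the mean curvature vector of the normal graph of $w$ is there equal to
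\begin{align}\label{eqn riemann}
H+\sum_{i,\pm}\frac{\mu(p_i)A_i}{2R^2}\,\varphi(y_i^\pm/R)\,e_i^\pm+o(1).
\end{align}
The sum is a Riemann sum. At every point of $\Sigma$, it equals $-\mu\nu_0+O(1/J)+o(1)$, where the constant in $O(1/J)$ depends only on $X$, the frame, $\mu$ and $\varphi$. This error includes the discarded indices. We now fix $J$ so large that \eqref{eqn riemann} is uniformly past timelike for small $R$.

\emph{Step iii. The surface near a pole.} Use the Fermi coordinates of $X$ at a pole, and write $a,e$ for its size and direction. On $|y|\leq2cR$,
\begin{align*}
w=-a\log(|y|/R)\,e+w_0(y),
\end{align*}
where $w_0$ is smooth, with derivatives $O(R^{2-j})$ of order $j\leq2$. The vector $H_0+\Delta w_0$ is again given by \eqref{eqn riemann}, so it is uniformly past timelike.

Put $z_1=-\zeta(-\log(2R/a))=O(R^2|\log R|)$. By \eqref{eqn zeta} and \eqref{eqn sigma}, on $cR\leq|y|\leq2cR$ the derivatives of order $j\leq2$ of
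\begin{align*}
\zeta(-\sigma(|y|))+z_1+a\log(|y|/R)\,e
\end{align*}
are $O(\epsilon|\log R|\,R^{2-j})$. On this annulus we interpolate by a cut-off function between $w$ and $\zeta(-\sigma)+z_1+w_0$. This changes the mean curvature vector by $O(\epsilon|\log R|)=o(1)$, so the graph stays trapped.

\emph{Step iv. Attaching trapped surfaces.} By lemma \ref{lem planes}, at each pole there is an admissible trapped surface tangent to $X$. By lemma \ref{lem open}, these surfaces can be taken from finitely many compact families independent of $R$. Near the point of tangency, each is a graph $z=h(y)$ over a disc of fixed radius, with $h(0)=0$ and $\partial h(0)=0$. Insert the neck of lemma \ref{lem neck} with
\begin{align*}
h_-=w_0+z_1,\qquad h_+=h+z_0,\qquad z_0=w_0(0)+z_1.
\end{align*}
The hypothesis on $h_+$ holds because $H_0+\Delta h(0)$ is the mean curvature vector of the tangent trapped surface. The end $s<0$ continues the graph of step iii. We close the end $s>0$ by lemma \ref{lem cap}, using a separate trapped surface for each pole.

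All estimates are uniform over the poles. For small $R$, the result is a trapped immersion of the connected sum of $\Sigma$ with finitely many admissible surfaces, and it is admissible.
\end{proof}

\begin{corollary}\label{cor disc}
A compact trapped disc whose boundary lies in $\cT$ is contained in $\cT$.
\end{corollary}
\begin{proof}
Let the disc be $X:\{|y|\leq1\}\to M$, with a unit spacelike normal field $\nu$, and let $|y_0|<1$. For small $|z|$, the map $(y,z)\mapsto\exp_{X(y)}(z\nu)$ is an immersed spacelike hypersurface. Restrict it to the ellipsoid
\begin{align*}
z=\delta\big(\pm\sqrt{1-|y|^2}-\sqrt{1-|y_0|^2}\big).
\end{align*}
This is a spacelike sphere through $X(y_0)$. For small $\delta$, its part over a fixed thin collar of $\{|y|=1\}$ lies in $\cT$. The remaining two sheets converge smoothly to the disc as $\delta\to0$, so they are trapped. Proposition \ref{pro pin} gives $X(y_0)\in\cT$.
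\end{proof}

\section{Equation of the trapping boundary}\label{sec 5}
In this section, we prove the first main theorem. Since $\cT$ is open, it is disjoint from $\cB=\partial\cT$.

\begin{lemma}\label{lem touch}
Let $p\in\cB$. Suppose that $u$ is smooth near $p$, that $u(p)=0$, $\ed u(p)\neq0$, and that $\{u>0\}\subset\cT$ near $p$. Then at $p$,
\begin{enumerate}[label=\alph*.]
\item $\ed u(Y)\leq0$ for every past timelike vector $Y$;
\item $\tr_P\Hess u\leq0$ for every spacelike plane $P\subset\ker\ed u$.
\end{enumerate}
\end{lemma}
\begin{proof}
We claim that
\begin{align}\label{eqn touch}
\tr_P\Hess u+\ed u(Y)\leq0
\end{align}
whenever $P\subset\ker\ed u$ is spacelike and $Y\perp P$ is past timelike. Suppose not. As $\ed u$ does not vanish on $P^\perp$, there is a symmetric form $\II$ on $P$, with values in $P^\perp$ and trace $Y$, such that the trace-free part of $\Hess u|_P+\ed u(\II)$ vanishes. This form is then positive definite. Take a surface through $p$ with tangent plane $P$ and second fundamental form $\II$. A small disc about $p$ in it is trapped, and $u>0$ on its boundary by \eqref{eqn hess}. Corollary \ref{cor disc} gives $p\in\cT$, a contradiction.

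For a., choose a plane $P\subset Y^\perp\cap\ker\ed u$ and multiply $Y$ by a large constant in \eqref{eqn touch}. For b., let $Y\to0$.
\end{proof}

Let $N$ be a smooth spacelike hypersurface through $p\in\cB$. We say that $N$ \emph{touches $\cB$ from the future} at $p$ if, near $p$, the open future side of $N$ is contained in $\cT$. It \emph{touches $\cB$ from the past} if, near $p$, this side contains $\cT$.

\begin{theorem}\label{thm structure}
Let $(M,g)$ be a smooth time-oriented four-dimensional Lorentzian manifold. Let $\cT$ be the union of its immersed closed trapped surfaces, or the union of its immersed trapped spheres, and let $\cB=\partial\cT$.
\begin{enumerate}[label=\alph*.]
\item $I^+(\cT)\subset\cT$. Hence $\cB$, if it is not empty, is an achronal Lipschitz hypersurface without boundary.
\item A spacelike hypersurface touching $\cB$ from the future at $p$ has $\lambda_1+\lambda_2\geq0$ at $p$.
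\item A spacelike hypersurface touching $\cB$ from the past at $p$ has $\lambda_1+\lambda_2\leq0$ at $p$.
\end{enumerate}
In particular, $\lambda_1+\lambda_2=0$ wherever $\cB$ is smooth and spacelike.
\end{theorem}
\begin{proof}
a. We use Bony's argument for invariant sets, see \cite{Re}. Let $x(t)$ be an integral curve of a smooth past timelike vector field $Y$, starting outside $\cT$. In a chart, let $d(t)$ be the Euclidean distance from $x(t)$ to $M\setminus\cT$. If $d(t)>0$ and $p$ is a nearest point, then lemma \ref{lem touch} applies to $u=d(t)^2-|\cdot-x(t)|^2$ and gives $(x(t)-p)\cdot Y(p)\leq0$. So the upper right derivative of $d^2$ is at most
\begin{align*}
2(x(t)-p)\cdot Y(x(t))\leq2(x(t)-p)\cdot\big(Y(x(t))-Y(p)\big)\leq Cd(t)^2.
\end{align*}
By Gronwall's inequality, $d$ stays zero. Every smooth past timelike curve is locally such an integral curve. Therefore none of them can enter $\cT$ from outside, which is the first claim. The second is the standard property of the boundary of a future set \cite[proposition 6.3.1]{HE}.

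b. This is lemma \ref{lem touch}.b for a defining function of the hypersurface.

c. Suppose that $\lambda_1+\lambda_2>0$ at $p$. Let $u$ be a defining function increasing to the future, and put $\tilde u=u+|x|^4$ in coordinates centred at $p$. On a small ball $\{|x|\leq\delta\}$, the level sets of $\tilde u$ are spacelike with $\lambda_1+\lambda_2>0$, and $\tilde u\geq\delta^4$ on $\cT\cap\{|x|=\delta\}$. As $p\in\cB$, some admissible trapped surface contains a point of the ball where $\tilde u<\delta^4$. Then $\tilde u$ has a local minimum on this surface inside the ball. There the tangent plane $P$ is tangent to a level set, so $\tr_P\Hess\tilde u<0$. Also $\ed\tilde u(H)<0$. By \eqref{eqn hess} the Laplacian is negative at a local minimum, which is impossible.
\end{proof}

\begin{corollary}
Let $N$ be a spacelike hypersurface foliated by surfaces with one null expansion zero and the other negative. If $N\subset\overline{\cT}$, then $N\subset\cT$. In particular, no piece of such a hypersurface is a piece of the trapping boundary.
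\end{corollary}
\begin{proof}
We have $I^+(N)\subset I^+(\overline\cT)=I^+(\cT)\subset\cT$. So $N$ would touch $\cB$ from the future at any common point. But the tangent planes of the leaves have $\tr_Pk=-g(H,n)<0$.
\end{proof}

\section{Spherically symmetric collapse}\label{sec 6}
In this section, we introduce the spacetimes of the second main theorem, and the hypersurfaces in which their trapped surfaces will be constructed.

\subsection{Gradient lines of the area radius}

\begin{definition}\label{def collapse}
A spherically symmetric collapse with inflowing mass is a smooth spacetime consisting of $\{v\in\R,\ r>0\}\times\mathbb S^2$, possibly together with a regular centre $\{r=0,\ v<v_c\}$, with the metric
\begin{align*}
g=-e^{2\beta}f\,\ed v^2+2e^{\beta}\ed v\,\ed r+r^2\big(\ed\theta^2+\sin^2\theta\,\ed\phi^2\big),\qquad f=1-\frac{2m}{r},
\end{align*}
and with $-\partial_r$ future-directed. We require that $\beta(v,r)$ and $m(v,r)$ are bounded, that $m\geq0$ and $\partial_vm\geq0$, and that $\cA=\{f<0\}$ is not empty. The final radius is $r_\infty=\sup_{\cA}r$.
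\end{definition}

The set $\cA$ is the union of the trapped round spheres. The gradient of $r$ is $e^{-\beta}\partial_v+f\partial_r$, so its integral curves solve
\begin{align}\label{eqn ode}
\frac{\ed r}{\ed v}=e^\beta f.
\end{align}
They generate the hypersurfaces orthogonal to $\partial_v$. This foliation extends smoothly over a regular centre. Indeed, near the centre there are smooth coordinates $(t,x)\in\R\times\R^3$ in which the rotations act linearly on $x$ and $r=|x|$, and then $\partial_t$ is a smooth timelike multiple of $\partial_v$. Thus every point $p$ determines a maximal solution $r_p(v)$, $v\geq v(p)$, of \eqref{eqn ode}.

\begin{definition}
The point $p$ is escaping if $r_p$ exists for all $v\geq v(p)$ and $\limsup_{v\to\infty}r_p(v)\geq r_\infty$. Otherwise $p$ is captured.
\end{definition}

\begin{lemma}\label{lem captured}
A point $p$ is captured if and only if $r_p(v_0)<r_0$ for some $(v_0,r_0)\in\cA$ with $v_0\geq v(p)$. In particular, the captured points form an open set containing $\cA$.
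\end{lemma}
\begin{proof}
If $(v_0,r_0)\in\cA$, then $r_0<r_\infty$, and $f(v,r_0)<0$ for all $v\geq v_0$ because $\partial_vm\geq0$. So a solution below $r_0$ at $v_0$ stays below $r_0$.

Conversely, let $p$ be captured. Since $e^\beta f$ is bounded above, $r_p$ can only cease to exist by approaching $r=0$. In that case it decreases somewhere, so it enters the open set $\cA$. If $r_p$ is global, choose a radius $r_0$ occurring in $\cA$ with $\limsup r_p<r_0$, and take $v_0$ large.
\end{proof}

\subsection{The barrier}
The next lemma is essentially the barrier of \cite{BS2}. We include its short proof.

\begin{lemma}\label{lem barrier}
No closed trapped surface contains an escaping point.
\end{lemma}
\begin{proof}
Suppose that $\Sigma$ does, and choose $v_1>\max_\Sigma v$. The function $F(p)=-r_p(v_1)$ is smooth near the escaping points of $\{v<v_1\}$. It is constant along \eqref{eqn ode}, so off the centre its gradient is $-\omega\partial_v$ with $\omega>0$.

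The escaping points of $\Sigma$ form a compact set. Let $p$ minimise $F$ on it. A point near $p$ with a smaller value of $F$ lies on a higher solution of \eqref{eqn ode}, so it is also escaping. Hence $p$ is a local minimum of $F$ on $\Sigma$.

On a spacelike plane $P\subset\ker\ed F$ we have $\ed r=e^\beta f\,\ed v$, and therefore
\begin{align*}
\tr_P\Hess F=-\frac\omega2\tr_P\mathcal L_{\partial_v}g=-\omega\,e^{2\beta}\,\frac{\partial_vm}{r}\,\big|\ed v|_P\big|^2\leq0.
\end{align*}
By continuity, the inequality also holds at the centre. Since $p\notin\cA$, the gradient of $F$ at $p$ is past causal and non-zero, so $\ed F(H)<0$. By \eqref{eqn hess}, $\Delta_\gamma F<0$ at $p$, a contradiction.
\end{proof}

\subsection{Shrinking hypersurfaces}
Let $N$ be an embedded spherically symmetric spacelike shell or ball, on which $r$ is a radial coordinate. We call $N$ \emph{shrinking} if $\tr_Pk<0$ for the planes $P$ tangent to its round spheres, and for all its tangent planes at the centre if it has one.

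\begin{lemma}\label{lem shrinking}
Every captured point $p\notin\cA$ lies on a shrinking hypersurface which contains a trapped round sphere of radius $r_0>r(p)$.
\end{lemma}
\begin{proof}
Consider a curve $r=r(v)$ with
\begin{align}\label{eqn steep}
r'>\max\{0,e^\beta f\}.
\end{align}
Its tangent $\partial_v+r'\partial_r$ has squared length $e^\beta(2r'-e^\beta f)>0$. The future unit normal $n$ of the hypersurface it generates is a positive multiple of $\partial_v+(e^\beta f-r')\partial_r$. Hence the round spheres have $\tr_Pk=2n(r)/r<0$, and the hypersurface is shrinking.

Let $r(p)>0$, and let $\bar r$ be the solution of $\bar r'=\max\{0,e^\beta f\}$ starting at $p$. Either it enters $\cA$, or it equals $r_p$. In both cases, by lemma \ref{lem captured}, $\bar r(v_0)<r_0$ for some $(v_0,r_0)\in\cA$. Replace the right hand side by a slightly larger smooth function. The new solution satisfies \eqref{eqn steep} and is still below $r_0$ at $v_0$. Continue it with a large slope until it passes $r=r_0$, which happens in $\cA$.

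If $p$ is on the centre, let $F$ be an invariant local defining function of the foliation orthogonal to $\partial_v$, increasing to the future. Its leaves are umbilic at the centre and have $n(r)=0$, so $k=0$ at $p$. Near $p$, the hypersurface $\{F+r^2=F(p)\}$ is then smooth and spacelike with negative definite $k$, and it satisfies \eqref{eqn steep} for $r>0$. Follow it to a nearby point, which is still captured, and continue as above. The corner can be smoothed because \eqref{eqn steep} is an open condition which is convex in $r'$.
\end{proof}

\begin{lemma}\label{lem band}
Let $\{r=r_1\}$ be a round sphere in a shrinking hypersurface $N$, and let $\theta_0\in[0,\pi]$. There is $c>0$ such that the surface $r=r_1+c(\theta-\theta_0)^2$ in $N$ is trapped for $\theta$ near $\theta_0$. If $N$ has a centre, then its equatorial plane is trapped near the centre.
\end{lemma}
\begin{proof}
At $\theta=\theta_0$ the surface is tangent to the round sphere. There $H_N$ is the sum of the mean curvature vector of the sphere in $N$, which points to decreasing $r$, and $c$ times a non-zero normal pointing to increasing $r$. Choose $c$ so that $H_N=0$. The equatorial plane also has $H_N=0$. In both cases \eqref{eqn slice} shows that $H$ is past timelike at the points in question, hence also near them.
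\end{proof}

\section{Construction of embedded trapped surfaces}\label{sec 7}
In this section, we construct an embedded trapped surface through each captured point. We fix an axis, and call a set invariant if it is invariant under the rotations about this axis.

\subsection{Saddle towers}
We use the following result of Karcher \cite{Kr}, see also \cite{PT}. The given vectors are the edges of a strictly convex equilateral polygon, and the surface is obtained from the conjugate of the Jenkins--Serrin graph over it.

\begin{theorem}[Karcher]\label{thm karcher}
Let $d_1,\dots,d_{2l}$, $l\geq2$, be distinct unit vectors in $\R^2$ with sum zero. There is a properly embedded minimal surface $\cK\subset\R^2\times\R$, periodic in the last coordinate, whose quotient is conformally a sphere with $2l$ punctures. Its ends are of Scherk type, asymptotic to translates of the half-planes $\R_+d_i\times\R$.
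\end{theorem}

At an end of Scherk type the Weierstrass forms have at most simple poles. So if $\tau$ is a conformal coordinate at the puncture, the immersion is a linear function of $(\log|\tau|,\arg\tau)$ plus a smooth function of $\tau$. In particular, each end converges to its half-plane exponentially, with all derivatives.

Let $\varphi$ be a smooth compactly supported function on the quotient. Solving the Poisson equation on the compact conformal sphere, with a point mass at one puncture, we obtain a periodic function $U$ with
\begin{align}\label{eqn U}
\Delta_\cK U=\varphi.
\end{align}
Near each puncture, $U$ is a multiple of $\log|\tau|$ plus a smooth function. Thus $\nabla U$ is bounded, $\nabla^2U$ decays exponentially, and along each end $U$ is exponentially close to an affine function on $\R^2$. Since the ends have distinct directions, $U$ extends to a smooth periodic function on $\R^3$ with bounded gradient.

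\subsection{Attaching a trapped surface with boundary}

\begin{lemma}\label{lem junction}
Let $N$ be an embedded spacelike hypersurface. Let $\Sigma,D\subset N$ be compact embedded two-sided trapped surfaces, with $\Sigma$ closed and $D\cap\Sigma=\partial D$, meeting transversally. Suppose that near $\partial D$, the hypersurface $N$ is spherically symmetric and $\Sigma,D$ are invariant.

Then for every neighbourhood $V$ of $\partial D$ there is a closed embedded trapped surface $\Sigma'$ in a spacelike hypersurface $N'$, with the following properties. $N'$ is arbitrarily $C^1$-close to $N$ and equal to it outside $V$. Outside $V$, the surface $\Sigma'$ consists of $D$ and finitely many sheets arbitrarily $C^2$-close to $D$ or $\Sigma$. These sheets are invariant wherever $N,\Sigma,D$ are.
\end{lemma}
\begin{proof}
Near each circle of $\partial D$, choose coordinates $(y_1,y_2,s)$ on $N$ in which the rotations are the translations of the periodic variable $s$, the metric is Euclidean along $y=0$, and
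\begin{align*}
\Sigma=\{y_2=0\},\qquad D=\{y\in\R_+d\},\qquad|d|=1.
\end{align*}
Let $t$ be the Gaussian time coordinate off $N$. Then $g=\eta+O(|y|+|t|)$.

\emph{Step i. Balancing the conormals.} Let $D'$ be a small one-sided perturbation of $D$ which meets $D$ only along $\partial D$, and near each circle is a half-plane $\{y\in\R_+d'\}$ with a unit vector $d'\neq d$. It is trapped.

Let $J$ be large, and let $t_1<\dots<t_J$ be equally spaced from $-1$ to $1$. The $J$ unit vectors with angles $\alpha+t_ib$ have a sum of direction $\alpha$ and length $\sum_i\cos(t_ib)$. This length takes every value in $[J-5,J-1]$ for some $b>0$ with $b=O(J^{-1/2})$. We can therefore choose two fans, each of $J$ distinct unit vectors, with the sums
\begin{align*}
-(J-3,0)\qquad\text{and}\qquad(J-3,0)-d-d'.
\end{align*}
The fans lie within $O(J^{-1/2})$ of $(-1,0)$ and $(1,0)$ respectively. Together with $d,d'$, they form $2J+2$ distinct unit vectors with sum zero.

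Take a tubular neighbourhood of $\Sigma$ whose height function is $y_2$ near $\partial D$. We replace $\Sigma$ by $J$ graphs in it. Near $\partial D$, the $i$th graph consists of the two half-planes given by the $i$th vector of each fan, counted by height. Away from $\partial D$, it has the constant height $t_iJ^{-1/2}$. In between we interpolate by a fixed invariant cut-off function, which preserves the strict ordering of the heights. On each side of $\partial D$, the graphs are $O(J^{-1/2})$ in $C^2$. So for large $J$ they are trapped, and they meet each other, $D$ and $D'$ only along $\partial D$. We fix such a $J$.

\emph{Step ii. Inserting a saddle tower.} In a small solid torus $\{|y|\leq\rho_0\}\subset V$ about each circle, we now have $2J+2$ trapped coordinate half-planes. Let $\cK$ be the surface of theorem \ref{thm karcher} for their directions. Let $\delta\to0$ through values for which the period of $\delta\cK$ divides that of $s$. For a constant $\Lambda>0$ and a function $\varphi\geq0$ to be chosen, with $U$ as in \eqref{eqn U}, consider the surface
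\begin{align*}
x=(y,s)\in\delta\cK,\qquad t=-\Lambda\delta^2\,U(x/\delta),\qquad|y|\leq\rho_0.
\end{align*}
On $\rho_0/2\leq|y|\leq\rho_0$ it is $O(\delta)$-close in $C^2$ to the half-planes. We join it to them there by a cut-off function, which keeps this part trapped. The result is a closed embedded surface $\Sigma'$. With the extension of $U$ and the same cut-off, the formula for $t$ defines a graph $N'\supset\Sigma'$ over $N$, with gradient $O(\delta)$.

\emph{Step iii. Estimate of the mean curvature vector.} It remains to treat $|y|\leq\rho_0/2$. Put $\omega=|y|/\delta$. Below, the constants $c,C$ do not depend on $\varphi$ and $\Lambda$, while the $O$-terms may. On $\delta\cK$ we have
\begin{align*}
&\Delta x=0,\qquad|\nabla^2x|\leq C\delta^{-1}e^{-c\omega},\\
&\Delta t=-\Lambda\varphi,\qquad|t|=O(\delta|y|+\delta^2),\qquad|\nabla t|=O(\delta),\qquad|\nabla^2t|=O(e^{-c\omega}).
\end{align*}
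The induced metric differs from that of $\delta\cK$ by at most $C|y|+O(\delta|y|+\delta^2)$. So \eqref{eqn H} gives
\begin{align*}
H=-\Lambda\varphi\,\partial_t+B+E+O(\delta),\qquad B=\big(\gamma^{ij}\Gamma(\partial_iX,\partial_jX)\big)^\perp,\qquad|E|\leq C\omega e^{-c\omega}.
\end{align*}
The vector $B$ depends smoothly on the point and the tangent plane alone, and $|B|\leq C$. For a coordinate half-plane, $B$ is its mean curvature vector. Hence along each end, $B$ is within $Ce^{-c\omega}+O(\delta)$ of a fixed compact set of past timelike vectors.

Choose $\omega_0$ so that $B+E$ is uniformly past timelike for $\omega\geq\omega_0$ and small $\delta$. Next choose $\varphi\geq0$ equal to $1$ for $\omega\leq\omega_0$. Then choose $\Lambda$ so large that $-\Lambda\partial_t+B+E$ is uniformly past timelike there. For small $\delta$, the surface $\Sigma'$ is trapped.
\end{proof}

\subsection{Embedded trapped surfaces through captured points}

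\begin{proposition}\label{pro embedded}
Every captured point $p$ lies on a connected embedded closed trapped surface contained in a spacelike hypersurface.
\end{proposition}
\begin{proof}
We may assume that $p\notin\cA$. Take $N$ and $r_0$ from lemma \ref{lem shrinking}, and choose the axis so that $p$ is the centre or has $\theta=0$.

\emph{Step i. A finite configuration of trapped bands.} We shrink a region $\{r<\psi(\theta)\}$ of $N$ by successive cuts, starting with $\psi=r_0$. A cut is given by a trapped invariant graph $r=q(\theta)$ over a closed interval, such that $q>\psi$ at its end points other than $0,\pi$. It replaces $\psi$ by $\min\{\psi,q\}$ on this interval. The part of the graph over $\{q\leq\psi\}$ is the new piece. After adding a small generic constant to $q$, the graphs of $q$ and $\psi$ meet transversally, away from the corners of $\psi$ and from $\theta=0,\pi/2,\pi$. The new piece is then a compact trapped surface. It meets the sphere $\{r=r_0\}$ and the earlier pieces exactly along its boundary, and it avoids their boundaries.

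Let $r_1$ be the infimum of $\max\psi$ over all finite sequences of cuts within $\{r>r(p)\}$. We claim that $r_1=r(p)$. Otherwise, for each $\theta_0\in[0,\pi]$, lower the surface of lemma \ref{lem band} slightly. This gives a trapped graph in $\{r>r(p)\}$ with $q(\theta_0)<r_1$, and with $q>r_1$ at its end points other than $0,\pi$. Finitely many of the sets $\{q<r_1\}$ cover $[0,\pi]$. Start from a sequence of cuts for which $\max\psi$ is below all these end point values, and cut with these finitely many graphs. Then $\max\psi<r_1$, a contradiction.

We can thus make $\max\psi$ as close to $r(p)$ as we wish, and add one last piece containing $p$ in its interior. If $r(p)>0$, we cut with the cap $q=r(p)+c\theta^2$ of lemma \ref{lem band}, varying $c$ slightly to obtain the generic position. If $p$ is the centre, we take the equatorial disc $\{r\leq\psi(\pi/2)\}$. Let $D_1,\dots,D_j$ be all the pieces, in order.

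\emph{Step ii. Removing the junctions.} Choose small disjoint neighbourhoods $V_i$ of $\partial D_i$, whose closures avoid $p$ and all later pieces. Let $\Sigma_0=\{r=r_0\}$. Suppose that $\Sigma_{i-1}$ is a closed embedded trapped surface in a spacelike hypersurface which equals $N$ outside $V_1\cup\dots\cup V_{i-1}$. Suppose also that, outside this set, $\Sigma_{i-1}$ consists of invariant sheets lying over the whole of $\Sigma_0,D_1,\dots,D_{i-1}$ and sufficiently $C^2$-close to them.

Then $D_i$ can meet $\Sigma_{i-1}$ only near $\partial D_i$, where these sheets are transversal to it. Trim or extend $D_i$ slightly, so that it ends on the first sheet it meets. Lemma \ref{lem junction}, applied in a smaller neighbourhood than $V_i$, gives a surface $\Sigma_i$ with the same properties. All surfaces here are two-sided, since $N$ is diffeomorphic to a subset of $\R^3$. The finitely many perturbations can be taken as small as required. The component of $\Sigma_j$ through $p$ is the desired surface.
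\end{proof}

\section{Location of the trapping boundary}\label{sec 8}
We can now prove the second main theorem.

\begin{theorem}\label{thm location}
For a point $p$ of a spherically symmetric collapse with inflowing mass, the following are equivalent.
\begin{enumerate}[label=\alph*.]
\item $p$ is captured.
\item $p$ lies on an immersed closed trapped surface.
\item $p$ lies on an immersed trapped sphere.
\item $p$ lies on a connected embedded closed trapped surface contained in a spacelike hypersurface.
\end{enumerate}
\end{theorem}
\begin{proof}
Both c. and d. imply b. By lemma \ref{lem barrier}, b. implies a. By proposition \ref{pro embedded}, a. implies d.

To show that a. implies c., let $\cT$ be the union of the immersed trapped spheres. It is open and spherically symmetric, and contains $\cA$. Suppose that $p\notin\cT$ is captured, and take $N$ and $r_0$ from lemma \ref{lem shrinking}. Let $r_1<r_0$ be the largest radius of a point of $N\cap\{r\leq r_0\}$ outside $\cT$. Lemma \ref{lem band}, with $\theta_0=0$ if $r_1>0$, gives a trapped disc through such a point, with boundary in $N\cap\{r_1<r<r_0\}\subset\cT$. This contradicts corollary \ref{cor disc}.
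\end{proof}

\begin{corollary}
In the Vaidya spacetime \eqref{eqn vaidya}, there is a unique solution $r_*$ on $v>0$ of
\begin{align*}
\frac{\ed r_*}{\ed v}=1-\frac{2m(v)}{r_*},\qquad\lim_{v\to\infty}r_*(v)=2m_\infty.
\end{align*}
Put $r_*(0)=\lim_{v\downarrow0}r_*(v)$. For each of the three classes of surfaces in theorem \ref{thm location}, the trapped region is
\begin{align*}
\cT=\{v>0,\ r<r_*(v)\}\cup\{v\leq0,\ v-r>-r_*(0)\}.
\end{align*}
In particular, closed trapped surfaces enter the flat region if and only if $r_*(0)>0$, and there the trapping boundary is a hyperplane of constant Minkowski time $t=v-r$.
\end{corollary}
\begin{proof}
Here $r_\infty=2m_\infty$. The escaping points form a closed union of solutions of \eqref{eqn ode}, and with a solution they contain all higher ones. They include $\{r\geq2m_\infty\}$ and avoid $\{r<2m\}$. For $v>0$ they therefore form the set $\{r\geq r_*(v)\}$, where $r_*$ is a solution with $2m\leq r_*\leq2m_\infty$. It is non-decreasing and tends to $2m_\infty$. It is the only solution with this limit, because $\partial_rf\geq0$ makes the distance between two solutions non-decreasing. Finally, the solution through a point $(v,r)$ of the flat region arrives at $v=0$ with radius $r-v$. It is escaping exactly when $r-v\geq r_*(0)$.
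\end{proof}

\begin{remark}
Suppose that $m=m_\infty$ for $v\geq\delta$. Then $2m_\infty-\delta\leq r_*(0)\leq2m_\infty$, since $0\leq r_*'\leq1$. As $\delta\to0$, the event horizon meets the centre at $t=-4m_\infty$, the trapping boundary meets it at $t=-2m_\infty$, and the radiation arrives at $t=0$. In this limit, closed trapped surfaces pass through exactly the second half of the time which a central observer spends inside the black hole.
\end{remark}

\end{document}
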